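\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\on}{\operatorname}
\newcommand{\wh}{\widehat}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\Eis}{\on{Eis}}
\newcommand{\Temp}{\on{Temp}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Gad}{\wh G_{\mathrm{ad}}}

\begin{document}

\title[Discrete series packets]{Discrete series packets and monodromy in the local Langlands parametrization for function fields}
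\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Throughout, $K$ is a local field of arbitrary characteristic $p>0$, with $q$ elements in its residue field. Its Weil group is $W$ and its inertia group is $I$. We fix a prime $\ell\neq p$ and identify $\Lambda=\overline{\mathbb Q}_\ell$ with $\mathbb C$. The group $G$ is split and semisimple, $\wh G$ is its dual group over $\Lambda$, and $\Gad=\wh G/Z(\wh G)$. Representations of $G(K)$ are smooth, and parabolic induction is normalized.

Let $F$ be the function field of a curve $Y$ over a finite field. V.~Lafforgue \cite{Laf} decomposes the space of cusp forms on $G(F)\backslash G(\mathbb A)$ into summands indexed by semisimple global parameters $\sigma$. We say that $\sigma$ is a parameter of the cuspidal representation $\Pi$ if $\Pi$ occurs in that summand, and we write $m(\Pi)$ for the multiplicity of $\Pi$ in the whole space. Genestier and Lafforgue \cite[Th\'eor\`eme 0.1]{GL} attach to each irreducible representation $\pi$ of $G(K)$ a semisimple parameter $\sigma_\pi:W\to\wh G(\Lambda)$. If $F_v=K$, then $\sigma_{\Pi_v}$ is the semisimplification of $\sigma|_W$. This construction forgets the monodromy operator, and it says nothing about the representations sharing a parameter.

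A continuous homomorphism $\varphi:W\to\wh G(\Lambda)$ is \emph{discrete} if its centralizer $S_\varphi$ is finite. We do not ask that it be semisimple, so its monodromy operator may be nonzero. Put $\bar S_\varphi=S_\varphi/Z(\wh G)$, and let $\Temp_\varphi$ be the set of irreducible tempered representations $\pi$ with $\sigma_\pi=\varphi^{\rm ss}$. We call a global parameter \emph{large} if its image is Zariski dense, or if its restriction at some place is the parameter of the Steinberg representation (with its regular unipotent monodromy).

One more notation is needed. Let $g\in G(K)$ be \emph{elliptic}, by which we mean that its centralizer is an anisotropic maximal torus $T$. The conjugacy classes $g_a$ in its stable class are indexed by the finite group $\ker(H^1(K,T)\to H^1(K,G))$, which is a quotient of the coroot lattice of $T$. A character $\kappa$ of this group therefore defines a semisimple conjugacy class in $\Gad$. For a class function $\Theta$ we put $\Theta^\kappa(g)=\sum_a\kappa(a)\Theta(g_a)$. The character of $\pi$ is denoted by $\Theta_\pi$.

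We refine the theorem of \cite{GL} above every discrete parameter, as follows.

\begin{thm}\label{main}
Let $\varphi$ be a discrete parameter. The elements of $\Temp_\varphi$ are square integrable, and $\Temp_\varphi$ has a canonical partition into finite sets, called packets. For each packet $\Sigma$ there are
\begin{itemize}
\item a subgroup $A\subset\bar S_\varphi$ and a class $\alpha\in H^2(A,\Lambda^\times)$, canonical up to conjugation,
\item a bijection $\pi\mapsto\rho_\pi$ from $\Sigma$ onto the set of irreducible $\alpha$-projective representations of $A$,
\end{itemize}
with the following properties.
\begin{itemize}
\item[a)] For $s\in A$ put $\Theta_s=\sum_{\pi\in\Sigma}\on{tr}\rho_\pi(s)\,\Theta_\pi$. For every elliptic $g$ we have $\Theta_s^\kappa(g)=0$ unless $\kappa$ is conjugate in $\Gad$ to $s$ or $s^{-1}$. In particular $\sum_{\pi\in\Sigma}\dim\rho_\pi\cdot\Theta_\pi$ is stable on the elliptic set.
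\item[b)] Suppose that $F_v=K$, that $\Pi=\Pi_v\otimes\Pi^v$ is cuspidal with a large parameter $\sigma$, and that $\sigma_{\Pi_v}=\varphi^{\rm ss}$. Then $\sigma|_W$ is conjugate to $\varphi$, the representation $\Pi_v$ lies in $\Temp_\varphi$, and
$$\frac{m(\pi\otimes\Pi^v)}{\dim\rho_\pi}=\frac{m(\Pi)}{\dim\rho_{\Pi_v}}\quad\text{for every $\pi$ in the packet of $\Pi_v$.}$$
Every element of $\Temp_\varphi$ arises as such a $\Pi_v$.
\item[c)] On the stack of $G$-bundles on the Fargues--Fontaine curve there is a Hecke eigensheaf with eigenvalue $\varphi$, monodromy included, whose stalk at the trivial bundle is a nonzero finite multiple of $\bigoplus_{\pi\in\Sigma}\pi^{\oplus\dim\rho_\pi}$, placed in degree $0$.
\end{itemize}
\end{thm}

Gan, Harris and Sawin \cite{GHS} showed, for $p>3$, that the parameter of a tempered representation has a unique pure completion. The first assertion of b) is the same application of Deligne's theorem. Their method does not describe the fibres, and it globalizes a non-cuspidal discrete series only up to its semisimple parameter.

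When the monodromy operator vanishes, $\varphi$ is a connected component of the stack of parameters, and the action of $\Rep(S_\varphi)$ on the fibre is due to Fargues and Scholze \cite[\S X.2]{FS}. In that case, over $p$-adic fields, Fu \cite{Fu} deduced stability from the trace formula of Hansen, Kaletha and Weinstein \cite{HKW}; see also \cite{Han}. The new case of Theorem~\ref{main} is that of nonzero monodromy, where packets are expected to mix supercuspidal and non-supercuspidal representations. Assertion c) is a weak form of the conjecture of Fargues \cite{Far} for these parameters. The recent work on the categorical conjecture \cite{HM,Cas} and on tame groups \cite{CF,Tame} is of a different kind: we assume no classical correspondence, use no construction of supercuspidal representations, and exclude no prime.

\begin{rem}
The theorem falls short of the local Langlands conjecture for $\varphi$. That conjecture predicts that there is exactly one packet, with $A=\bar S_\varphi$ and $\alpha=1$. We do not prove this. We do not show that $\Temp_\varphi$ is nonempty (see \cite{BHT} for a conditional result), nor that every square integrable representation has a discrete parameter. We treat only split semisimple groups.
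\end{rem}

The proof localizes the category of \cite{FS} at $\varphi$, which is an open point of the stack of parameters but in general not a closed one. The main observation is that this localization kills the Eisenstein series whose exponent lies in a closed half-space. The remaining sheaves satisfy a geometric form of Casselman's criterion. On an unstable stratum their stalks and costalks have exponents of opposite signs, as in weighted cohomology \cite{GHM}, and so the localized category is semisimple. The cohomology of global shtukas then shows that no discrete series has been lost. The idea of reading the monodromy operator in a derived category of representations goes back to Dat \cite{Dat}.

\section{Statement with Hecke operators and first reductions}\label{s-red}

From now on $\Bun_G$ is the stack of $G$-bundles on the Fargues--Fontaine curve of $K$, and $\mc D=D_{\rm lis}(\Bun_G,\Lambda)$. We use the following results. The first three also hold for the Levi subgroups of $G$.

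\smallskip
(A) \cite[\S VII.7]{FS}. The strata $i_b$ of $\Bun_G$ are indexed by $b\in B(G)$, and sheaves on a stratum are complexes of representations of $G_b(K)$. Each connected component has a unique basic stratum, which is open. The functor $i_b^*$ has a left adjoint $i_{b\sharp}$, and $i_{b!}$ has a right adjoint $i_b^!$. An object with finite support is a successive extension of the extensions by zero of its stalks. An object is compact if and only if it has finite support and compact stalks. Representations of finite length are compact. We write $[\pi]=i_{1!}\pi$.

(B) \cite[\S\S IX.2, X.1]{FS}. Quasi-coherent complexes on the stack of parameters $\mc X=Z^1(W,\wh G)/\wh G$ act on $\mc D$, and perfect complexes preserve compact objects. We denote this action by $*$. The vector bundle attached to $V\in\Rep(\wh G)$, with its tautological action of $W$, acts as the Hecke operator $T_V$. If $V\in\Rep(\Gad)$, then $T_V$ preserves each component of $\Bun_G$.

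(C) \cite[Theorem I.9.6, \S IX.7]{FS}. The action of $\mc O(\mc X)$ defines the semisimple parameters of irreducible representations. They are compatible with twists, central characters and parabolic induction, and they agree with the $\sigma_\pi$ of \cite{GL} by \cite{LH1}. It follows that a Bernstein component contains only finitely many cuspidal supports with a given parameter. So a representation killed by a maximal ideal of $\mc O(\mc X)$ attached to a parameter is a union of representations of finite length.

(D) \cite{Mey}. If $\pi$ is irreducible tempered and $\pi'$ is irreducible square integrable, then $\Ext^n_{G(K)}(\pi,\pi')=0$ unless $n=0$ and $\pi\simeq\pi'$.
\smallskip

Fix a discrete $\varphi$. Put $\lambda=\varphi^{\rm ss}$ and let $\mf n\subset\mc O(\mc X)$ be the ideal of $\lambda$. We check in Section~\ref{s-eq} that $j:BS_\varphi\to\mc X$ is an open immersion. Let
$$L=j_*\mc O*(-):\mc D\to\mc D,$$
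and let $\mc D_\varphi$ be the essential image of $L$. This full subcategory is stable under direct sums and summands, and its objects are killed by $\mf n$. The functor $L$ is left adjoint to the inclusion, takes compact objects to compact objects of $\mc D_\varphi$, and commutes with the $T_V$. The category $\Rep(S_\varphi)$ acts on $\mc D_\varphi$. On this category $T_V$ is the action of $V|_{S_\varphi}$, and $W$ acts through $\varphi$. Let $\mc D^0_\varphi$ be the part supported on the component of the trivial bundle. It is stable under $\Rep(\bar S_\varphi)$.

Let $P$ be a parabolic subgroup with Levi quotient $M$, and $\tau$ an irreducible representation of an inner form of $M$. Its \emph{exponent} $e(\tau)\in X^*(M)\otimes\mathbb R$ records the absolute value of its central character. It is normalized by $e(\delta_P^{1/2})=\varrho_P$, the half sum of the roots in the unipotent radical. We write $(\ ,\ )$ for the Killing form of $\wh G$. Casselman's criterion \cite[III.1.1]{Wal} says that $\pi$ is square integrable if and only if, for each maximal $P$, all exponents $e$ of its normalized Jacquet module along $P$ satisfy $(e,\varrho_P)>0$.

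Theorem~\ref{main} will follow from four statements. The first is local.

\begin{prop}\label{p-local}
\begin{itemize}
\item[(i)] If $P\neq G$ and $\tau$ is an irreducible representation of $M(K)$ with $(e(\tau),\varrho_P)\geq0$, then $L[\Ind_P^G\tau]=0$.
\item[(ii)] There is a set $\Sigma_\varphi\subset\Temp_\varphi$ of square integrable representations such that $i_1^*$ is an equivalence from $\mc D_\varphi^0$ onto the full subcategory of $D(G(K))$ formed by the direct sums of shifts of elements of $\Sigma_\varphi$.
\end{itemize}
\end{prop}

Let $\mc C\subset\mc D$ be the thick subcategory generated by the $T_V[\pi]$, where $V\in\Rep(\Gad)$ and $\pi$ is irreducible with $\sigma_\pi=\lambda$. Given $\Pi$ as in Theorem~\ref{main}~b), choose a nonempty level $N^v$ away from $v$ at which $\Pi^v$ has invariant vectors. Let $\mc H^v$ be the Hecke algebra of $G(\mathbb A^v)$ at this level, and $\mathbb T\subset\mc H^v$ the spherical Hecke algebra outside $N^v$ and $v$. Let $\mc A$ be the space of cusp forms of level $N^v$ away from $v$ on which $\mathbb T$ acts as on $\Pi$. It is a semisimple representation of $G(K)$.

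\begin{prop}\label{p-global}
In this situation $\sigma|_W$ is conjugate to $\varphi$, and there is a contravariant cohomological functor $(\Phi^n)_{n\in\mathbb Z}$ from $\mc C$ to $\mc H^v$-modules such that
\begin{itemize}
\item[(i)] $\Phi^n(T_V[\pi])\simeq\Ext^n_{G(K)}(\pi,\mc A)^{\oplus\dim V}$, for $V\in\Rep(\Gad)$ and $\pi$ of finite length with all constituents of parameter $\lambda$;
\item[(ii)] if $B,B'\in\mc C$ and $LB\simeq LB'$, then $\Phi^n(B)\simeq\Phi^n(B')$.
\end{itemize}
\end{prop}

\begin{lem}\label{l-glob}
Every $\pi\in\Temp_\varphi$ is the component at $v$ of a cuspidal representation having a large parameter.
\end{lem}

\begin{prop}\label{p-char}
Let $\pi\in\Temp_\varphi$, $V\in\Rep(\Gad)$, and let $g$ be elliptic. The character of the virtual representation $i_1^*T_V[\pi]$ takes at $g$ the value
$$\sum_{\mu}\dim V(\mu)\,\Theta_\pi(g_{\varepsilon\mu}).$$
Here $\mu$ runs over the coroot lattice of the centralizer of $g$, and the sign $\varepsilon$ depends only on conventions.
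\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}, assuming these four statements]
\emph{Step 1.} In the situation of Proposition~\ref{p-global}, every constituent $\pi_1$ of $\mc A$ with parameter $\lambda$ is square integrable. Otherwise Casselman's criterion and second adjointness give a nonzero map $\Ind_P^G\tau\to\pi_1$, with $P$ maximal, $\tau$ irreducible and $(e(\tau),\varrho_P)\geq0$. Then $\Phi^0([\Ind_P^G\tau])\neq0$. This contradicts Propositions~\ref{p-local}(i) and \ref{p-global}(ii). In particular $\Pi_v\in\Temp_\varphi$. By (D), we also see that $\Phi^n(T_V[\pi])=0$ for $n\neq0$ and $\pi\in\Temp_\varphi$.

\emph{Step 2.} Let $\pi\in\Temp_\varphi$. Lemma~\ref{l-glob} provides a functor $\Phi$ with $\Phi^0([\pi])\neq0$, so $X_\pi:=L[\pi]$ is nonzero. For $X\in\mc D^0_\varphi$ we have $\RHom(X_\pi,X)=\RHom(\pi,i_1^*X)$. By Proposition~\ref{p-local}(ii) and (D), this forces $\pi\in\Sigma_\varphi$ and $i_1^*X_\pi=\pi$. Thus $\Sigma_\varphi=\Temp_\varphi$.

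\emph{Step 3.} For $V\in\Rep(\Gad)$ the object $T_VX_\pi$ is compact in $\mc D^0_\varphi$, hence is a finite sum of objects $X_{\pi'}[n]$. Given such a summand, choose $\Phi$ with $\Phi^0([\pi'])\neq0$. Proposition~\ref{p-global}(ii) and Step 1 give $n=0$. So
\begin{equation}\label{e-n}
T_VX_\pi\simeq\bigoplus_{\pi'}X_{\pi'}^{\oplus n_V(\pi,\pi')}.
\end{equation}
Every representation of $\bar S_\varphi$ is a summand of some $V$. The finite sums of the $X_\pi$ therefore form a semisimple module category over $\Rep(\bar S_\varphi)$. We define the packets as the sets of simple objects of its indecomposable summands. They are finite, since $\bar S_\varphi$ is. By \cite[Theorem 3.2]{Ost}, each summand is equivalent to the category of $\alpha$-projective representations of $A$, for a pair $(A,\alpha)$ that is unique up to conjugation. We choose such an equivalence and let $\rho_\pi$ be the image of $X_\pi$. Then $n_V(\pi,\pi')=\dim\Hom_A(\rho_{\pi'},V\otimes\rho_\pi)$. The elements $x_s=\sum_{\pi\in\Sigma}\on{tr}\rho_\pi(s)\,\pi$ span $\Lambda[\Sigma]$, and
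\begin{equation}\label{e-eig}
n_V(x_s)=\on{tr}(s^{-1}\mid V)\,x_s .
\end{equation}

\emph{Step 4.} We prove b). Apply $\Phi^0$ to \eqref{e-n} and count the simple $\mc H^v$-module attached to $\Pi^v$. The linear form $\mathbf m:\pi\mapsto m(\pi\otimes\Pi^v)$ then satisfies $\mathbf m\circ n_V=\dim V\cdot\mathbf m$. Taking $V$ faithful in \eqref{e-eig}, we get $\mathbf m(x_s)=0$ for $s\neq1$. By orthogonality of characters, $\mathbf m(\pi)$ is proportional to $\dim\rho_\pi$ on $\Sigma$. The other assertions of b) have been obtained already.

\emph{Step 5.} For c), let the regular representation of $S_\varphi$ act on $X_\pi$. The regular representation is the direct image of $\mc O$ under the point $\varphi$ of $BS_\varphi$, so by the projection formula the result is an eigensheaf with eigenvalue $\varphi$. Its part on the neutral component is obtained from the regular representation of $\bar S_\varphi$. It thus corresponds to a multiple of $\Lambda[A]\otimes\rho_\pi$, which is a multiple of $\bigoplus_\rho\rho^{\oplus\dim\rho}$.

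\emph{Step 6.} We prove a). The object $B=T_V[\pi]$ is compact and killed by $\mf n$. It has therefore finitely many nonzero stalks, all of finite length. The complexes $i_b^!X_{\pi'}$ are admissible, because $\RHom(B',X_{\pi'})=\RHom(LB',X_{\pi'})$ is finite dimensional for every compact $B'$. Hence
$$n_V(\pi,\pi')=\chi\big(\RHom(B,X_{\pi'})\big)=\sum_b\chi\big(\RHom(i_b^*B,i_b^!X_{\pi'})\big).$$
The Euler--Poincar\'e pairing vanishes on a group with noncompact centre, as one sees by twisting one argument by an unramified character. So only $b=1$ contributes, and by adjunction the pairing also vanishes on properly induced representations. By the Langlands classification, the class of $i_1^*B$ is a combination of elements of $\Temp_\varphi$ and of properly induced representations. By (D), the coefficient of $\pi'$ in it is $n_V(\pi,\pi')$. Induced characters vanish on elliptic elements. Proposition~\ref{p-char} and \eqref{e-eig} now give
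$$\on{tr}(s^{-1}\mid V)\,\Theta_s^\kappa(g)=\on{tr}(\kappa^{-\varepsilon}\mid V)\,\Theta_s^\kappa(g)$$
for all $V\in\Rep(\Gad)$. Characters separate semisimple classes, and a) follows.
\end{proof}

\section{An inequation for the open orbit}\label{s-eq}

Fix a geometric Frobenius element $\Fr$. A number of absolute value $q^{n/2}$ is said to have weight $n$. The weights of $\Fr$ under a parameter define a real cocharacter of $\wh G$, which we call its \emph{weight cocharacter}.

View $\varphi$ as a Weil--Deligne parameter. The unipotent part of Frobenius lies in $S_\varphi$, so it is trivial and the parameter is of the form $(\lambda,N)$. It comes from a homomorphism $\psi:W\times SL_2\to\wh G$. The group $\psi(W)$ is finite, since a power of $\psi(\Fr)$ lies in $S_\varphi$. So the weight cocharacter $h$ of $\lambda$ is the neutral element of an $\mf{sl}_2$-triple containing $N$, with $[h,N]=-2N$.

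The kernel of $\on{ad}N$ has weights $\leq0$. Hence $H^2(W,\wh{\mf g})$, which is dual to $H^0(W,\wh{\mf g}(1))$, vanishes. As $H^0=0$ and the Euler characteristic is zero, $H^1$ vanishes too. By \cite[\S VIII.2]{FS}, $j$ is an open immersion.

Use the Killing form to regard $h$ as a rational character, and choose an integer $c>0$ such that $ch$ lies in the root lattice. Let $V_h\in\Rep(\Gad)$ be irreducible with extremal weight $ch$, and put $k=c(h,h)$. As $h$ is conjugate to $-h$, the representation $V_h$ is self-dual. The Cauchy--Schwarz inequality gives the following fact.

\smallskip
\noindent$(\ast)$ The $h$-weights of $V_h^{\otimes n}$ lie in $[-nk,nk]$. The two extreme weight spaces are lines, on which a maximal torus containing $h$ acts by $\pm nch$.
\smallskip

In particular $N^{nk}\neq0$ on $V_h^{\otimes n}$. Fix $\gamma\in I$ with $\lambda(\gamma)=1$ and with nonzero image in $\mathbb Z_\ell(1)$. Let
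$$f=(\gamma-1)^k,$$
regarded as an endomorphism of the vector bundle $V_h$ on $\mc X$.

\begin{lem}\label{l-open}
Let $\varphi'$ be a parameter with semisimplification $\lambda$. Then $f(\varphi')\neq0$ if and only if $\varphi'$ is conjugate to $\varphi$.
\end{lem}

\begin{proof}
We know that $f(\varphi)\neq0$. Suppose that $f(\varphi')\neq0$, and let $(\lambda,N')$ be the Frobenius semisimplification of $\varphi'$. Then $N'^k\neq0$ on $V_h$. The reductive Lie algebra $\mf c=\wh{\mf g}^{\psi(W)}$ is graded by $h$, and $N'\in\mf c_{-2}$. Complete $N'$ to a graded $\mf{sl}_2$-triple in $\mf c$, with neutral element $h'$. Since $h-h'$ commutes with this triple, $(h-h',h')=0$. The nonvanishing of $N'^k$ gives
$$c|h|^2=k\leq c|h||h'|.$$
These two relations imply $h'=h$. Thus $[\mf c_0,N']=\mf c_{-2}=[\mf c_0,N]$. So $N'$ and $N$ both lie in the open orbit of the centralizer of $\lambda$ on $\mf c_{-2}$, and we may assume $N'=N$. The unipotent part of Frobenius in $\varphi'$ then lies in $S_\varphi$, and is trivial.
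\end{proof}

\begin{lem}\label{l-levi}
Let $M$ be a proper Levi subgroup, and $\lambda_M$ a semisimple parameter of $M$ whose image in $\wh G$ is conjugate to $\lambda$. Let $\tau$ be a compact sheaf on $\Bun_M$ killed by the ideal $\mf n_M$ of $\lambda_M$. Then $(\gamma-1)^{nk}=0$ on $T_{V_h^{\otimes n}}\tau$ for large $n$.
\end{lem}

\begin{proof}
Let $R$ be the ring of functions on the component of $Z^1(W,\wh M)$ containing $\lambda_M$. There $\gamma$ is unipotent. Put $\mathbf N=\log\gamma$, choose $d$ with $\mathbf N^d=0$ on $V_h$, and let $\mf a\subset R$ be generated by the matrix entries of $\mathbf N^k$ on $V_h$. Since $\varphi$ does not factor through a proper Levi subgroup, Lemma~\ref{l-open} shows that $\mf a$ vanishes at every point above $\lambda_M$. So a power of $\mf a$ lies in $\mf n_MR$.

On $V_h^{\otimes n}$ the operator $\mathbf N^{nk}$ is a combination of terms $\mathbf N^{a_1}\otimes\dots\otimes\mathbf N^{a_n}$ with $a_i<d$ and $\sum a_i=nk$. In each term at least $n/d$ of the $a_i$ are $\geq k$. For large $n$ the entries of $\mathbf N^{nk}$ therefore lie in $\mf n_MR$. Taking $\wh M$-invariants, we write $\mathbf N^{nk}$ as an $\mf n_M$-linear combination of equivariant endomorphisms. It acts by zero on $T_{V_h^{\otimes n}}\tau$, and so does its multiple $(\gamma-1)^{nk}$.
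\end{proof}

Let $\Kos$ be the Koszul complex on $\mc X$ of the section $f$ of $\on{End}(V_h)$. Let $\mc C_0\subset\mc C$ be the thick subcategory generated by the $\Kos*B$ for $B\in\mc C$.

\begin{lem}\label{l-quot}
\begin{itemize}
\item[(i)] If $B\in\mc D$ and $(\gamma-1)^{nk}=0$ on $T_{V_h^{\otimes n}}B$ for some $n$, then $LB=0$.
\item[(ii)] The functor $L$ induces a fully faithful functor $\mc C/\mc C_0\to\mc D_\varphi$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The endomorphism $(\varphi(\gamma)-1)^{nk}$ of $V_h^{\otimes n}|_{S_\varphi}$ is nonzero. It is thus split injective on some nonzero subrepresentation $\rho$, and so $\rho*LB=0$. Now $LB$ is a summand of $(\rho^*\otimes\rho)*LB$.

(ii) We work on the component of $\mc X$ containing $\varphi$, which is the quotient of an affine scheme by $\wh G$. Let $j'$ be the inclusion of the open substack $\{f\neq0\}$, and $\Gamma$ the fibre of $\mc O\to j'_*\mc O$. The complex $\Gamma$ is supported on $\{f=0\}$, and $Z(\wh G)$ acts trivially on it. So it lies in the localizing subcategory generated by the $V\otimes\Kos$ with $V\in\Rep(\Gad)$. For $B\in\mc C$, it follows that $\Gamma*B$ lies in the localizing subcategory generated by $\mc C_0$, while $j'_*\mc O*B$ is right orthogonal to $\mc C_0$. Since the objects of $\mc C$ are compact,
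$$\Hom_{\mc C/\mc C_0}(B',B)=\Hom(B',j'_*\mc O*B).$$
By Lemma~\ref{l-open}, $BS_\varphi$ is open and closed in $\{f\neq0\}$, and its complement there has no point above $\lambda$. As a power of $\mf n$ kills $B$, we get $j'_*\mc O*B=LB$.
\end{proof}

\section{Eisenstein series and proof of Proposition~\ref{p-local}}\label{s-eis}

For a parabolic subgroup $P$, consider $\Bun_M\xleftarrow{\mf q}\Bun_P\xrightarrow{\mf p}\Bun_G$ and put
$$\Eis_P(\tau)=\mf p_!\mf q^*(\tau\otimes\delta_P^{1/2}).$$
Here $\delta_P^{1/2}$ is regarded as a local system of rank one on $\Bun_M$. Up to a shift on each component, this is the normalized functor of \cite{HI,HHS}. For the six operations with coefficients in $\Lambda$ we refer to \cite{Sch25,HM}.

We apply $\Eis_P$ to an irreducible representation $\tau$, placed on a basic stratum of $\Bun_M$ and extended by zero, in the following three cases. If the stratum is that of the trivial bundle, then
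\begin{equation}\label{e-E1}
\Eis_P(\tau)=[\Ind_P^G\tau].
\end{equation}
If $b\in B(G)$ is not basic, let $M$ be the centralizer of its Newton point, so that $G_b(K)$ is the automorphism group of a basic $M$-bundle. Let $P$ be the Harder--Narasimhan parabolic and $P^-$ its opposite. By \cite{HI} (see also \cite{HHS}), up to shifts,
\begin{equation}\label{e-E2}
\Eis_P(\tau)=i_{b!}(\tau\otimes\delta_P^{1/2}),\qquad
\Eis_{P^-}(\tau)=i_{b\sharp}(\tau\otimes\delta_P^{1/2}).
\end{equation}
The twist is the same in both formulas. In all three cases the Eisenstein series is compact, and it is killed by a power of the ideal of the image in $\wh G$ of the parameter of $\tau$ \cite[Theorem IX.7.2, Corollary IX.7.3]{FS}.

Twisting a representation of $M(K)$ by $\delta_P^{-1/2}$ adds to its weight cocharacter a central cocharacter $\omega$ of $\wh M$. Let $h_M$ be the weight cocharacter of the parameter of $\tau$. By compatibility with central characters, the central part of $h_M$ is $\pm2e(\tau)$, and $\omega=\mp2\varrho_P$ with the opposite sign. Therefore
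\begin{equation}\label{e-sign}
(\omega,h_M)=-4(\varrho_P,e(\tau)).
\end{equation}
For $V\in\Rep(\wh G)$, let $V=\bigoplus V^i$ be the grading by $\omega$. The next lemma is the standard computation of \cite{BG}. We go through it because the direction of the filtration matters.

\begin{lem}\label{l-fil}
The object $T_V\Eis_P(\tau)$ has a finite $W$-equivariant increasing filtration whose $i$-th graded piece is $\Eis_P(T_{V^i}\tau)[-i]$.
\end{lem}

\begin{proof}
By base change, $T_V\mf p_!$ is a direct image with compact support from the stack of modifications $\mc E_1\dashrightarrow\mc E_2$ in which $\mc E_1$ has a reduction to $P$. Stratify this stack by semi-infinite orbits. On each stratum the reduction extends to $\mc E_2$, and the strata are unions of components of the Hecke stack $\Hck_P$.

Push the Satake sheaf of $V$ along the map $\Hck_P\to\Hck_M\times_{\Bun_M}\Bun_P$ that remembers the $P$-bundle $\mc E_2$. The result is the constant term of that sheaf \cite[\S VI.7]{FS}. On the stratum where this constant term lies in perverse degree $i$, it is a Satake sheaf of $M$ twisted by $[-i](-i/2)$. This Tate twist is the one in the embedding of dual groups in \cite[\S IX.7.1]{FS}. By \cite[Corollary IX.7.3]{FS}, it is the twist of parameters by $\delta_P^{-1/2}$. So the Satake sheaf in question is that of $V^i$, and the twist is cancelled by the factor $\delta_P^{1/2}$ in $\Eis_P$. This gives the graded pieces.

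For fixed $\mc E_2$, the boundary of the semi-infinite orbits of index $i$ consists of orbits of smaller index. For fixed $\mc E_1$ the relative position is inverted, and the boundary has larger index. So the union of the strata of index $\leq i$ is open, and it gives a subobject.
\end{proof}

\begin{lem}\label{l-kill}
Let $Q$ be a proper parabolic subgroup, and let $\Eis_Q(\tau)$ be one of the objects \eqref{e-E1}, \eqref{e-E2}. If $(e(\tau),\varrho_Q)\geq0$, then $L\Eis_Q(\tau)=0$.
\end{lem}

\begin{proof}
This is clear unless the parameter $\lambda_M$ of $\tau$ has image $\lambda$, which we now assume. Take $n$ as in Lemma~\ref{l-levi}, put $V=V_h^{\otimes n}$, and let $B=T_V\Eis_Q(\tau)$, with its filtration $B_{\leq i}$ and graded pieces $\on{gr}_i$.

By the Cayley--Hamilton theorem, the characteristic polynomial of $\lambda_M(\Fr)$ on $V^i$ kills $\Fr$ on $\on{gr}_i$. The product of these polynomials kills $\Fr$ on every $B_{\leq i}$. So there are polynomials $e_+,e_-$ in $\Fr$ which act on all these objects as the projectors onto the parts of weight $nk$ and $-nk$. Put
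$$u=e_-(\gamma-1)^{nk}e_+\in\Lambda[W].$$
On $B$ the operator $\log\gamma$ lowers weights by $2$, and all weights lie in $[-nk,nk]$. Hence $u=(\gamma-1)^{nk}$ on $B$. By Lemma~\ref{l-quot}(i), it suffices to show that $u=0$ on $B$.

Put $i_0=nc(\omega,h_M)$. By $(\ast)$, we have $e_+\on{gr}_i=0$ for $i\neq i_0$, and $e_-\on{gr}_i=0$ for $i\neq-i_0$. Thus $e_+B_{\leq i_0}\to e_+B$ is an isomorphism, and it suffices to show that
$$u:e_+B_{\leq i_0}\to e_-B_{\leq i_0}$$
vanishes. By \eqref{e-sign}, $i_0\leq0$. If $i_0<0$, the target is zero. If $i_0=0$, the map is identified with $u:e_+\on{gr}_0\to e_-\on{gr}_0$, which vanishes by Lemma~\ref{l-levi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-local}]
Part (i) is a case of Lemma~\ref{l-kill}.

For (ii), we begin with a remark. Let $\mc M$ be a complex of representations of a reductive group over $K$, whose cohomology groups are unions of representations of finite length. Then $\mc M$ is the direct sum of its generalized eigencomplexes $\mc M_\chi$ under the Bernstein centre, and there are no maps between the parts belonging to different $\chi$. If $\mc M_\chi\neq0$, then $\RHom(\tau,\mc M)\neq0$ for some irreducible $\tau$ of infinitesimal character $\chi$. Indeed, take a projective generator of the block and form its Koszul complex for generators of the ideal of $\chi$. This complex has cohomology of finite length, and has a nonzero map to a shift of $\mc M_\chi$. The exponent of $\tau$ depends only on $\chi$, so we may speak of the exponents of $\mc M$.

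Let $X,X'\in\mc D^0_\varphi$. By (C), the remark applies to their stalks and costalks. Let $b$ be non-basic, with Harder--Narasimhan parabolic $P$. By \eqref{e-E2}, Lemma~\ref{l-kill} and adjunction, the exponents $e$ of $i_b^!X'\otimes\delta_P^{-1/2}$ satisfy $(e,\varrho_P)<0$. Using $P^-$ instead, we find that those of $i_b^*X\otimes\delta_P^{-1/2}$ satisfy $(e,\varrho_P)>0$. Hence
$$\RHom(i_b^*X,i_b^!X')=0.$$
Write $X$ as the colimit of the extensions by zero of its restrictions to quasi-compact open substacks, and use (A). We obtain $\RHom(X,X')=\RHom(i_1^*X,i_1^*X')$. So $i_1^*$ is fully faithful.

Next let $P$ be maximal. By (i), second adjointness and the remark, the exponents of the Jacquet module of $i_1^*X$ along $P^-$ satisfy $(e,\varrho_{P^-})>0$. By Casselman's criterion, all irreducible subquotients of the cohomology of $i_1^*X$ are square integrable. Their parameter is $\lambda$. By (D), the cohomology is semisimple and $i_1^*X$ is the direct sum of its shifted cohomology groups. Finally, $\mc D^0_\varphi$ is stable under direct sums and summands, so its essential image has the form stated.
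\end{proof}

\section{Globalization of tempered representations}\label{s-glob}

We first recall what purity gives. Let $\sigma$ be a semisimple global parameter. By \cite[Corollaire VII.8]{LLaf}, the irreducible constituents of the $V\circ\sigma$ are pure for our identification of $\Lambda$ with $\mathbb C$. Their weights define a real cocharacter $\nu$ centralizing $\sigma$. By \cite[1.8.4]{Del}, the weight cocharacter of $\sigma$ at any place $x$ is
\begin{equation}\label{e-wt}
h_x+\nu,\qquad\text{with }(h_x,\nu)=0,
\end{equation}
where $h_x$ is a neutral element for the monodromy operator at $x$.

\begin{proof}[Proof of Lemma~\ref{l-glob}]
Take $F=\mathbb F_q(t)$ with $F_v=K$, and three other places $w,y,u$. Put $S=\{v,w,y\}$. Let $\pi_v=\pi$, let $\pi_w$ be the Steinberg representation, and let $\pi_y$ be tempered and unramified.

We use the usual Poincar\'e series, as in \cite{GL,GHS}. Let $\xi\in C_c^\infty(G(F_S))$, let $\xi_u$ be a supercuspidal matrix coefficient of $G(F_u)$, and let $U'$ be a compact open subgroup at the remaining places. The Poincar\'e series $\mc P$ of $\xi\otimes\xi_u\otimes1_{U'}$ is cuspidal. If $\Omega\subset G(F_S)$ is compact and $U'$ is small enough, then $\langle g\mc P,\mc P\rangle$ is a fixed positive multiple of $\langle g\xi,\xi\rangle$ for $g\in\Omega$. So the cuspidal spectrum weakly contains $L^2(G(F_S))$. There are therefore cuspidal representations $\Pi_n$ with $\Pi_{n,x}\to\pi_x$ in the Fell topology, for all $x\in S$. Let $\sigma_n$ be a parameter of $\Pi_n$.

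Cuspidal supports vary continuously on the unitary dual \cite{Tad}. By \eqref{e-wt} at $y$, the cocharacters $\nu_n$ tend to $0$. At $v$, let $(M,\tau)$ be the cuspidal support of $\pi$. For large $n$, that of $\Pi_{n,v}$ is $(M,\tau\chi_n)$, with $\chi_n$ unramified and tending to $1$. So $\sigma_{\Pi_{n,v}}$ is the unramified twist of $\lambda$ by the corresponding element $z_n\in Z(\wh M)^\circ$, and $z_n\to1$.

Let $N_n$ be the monodromy operator of $\sigma_n$ at $v$. There are finitely many conjugacy classes of neutral elements. So \eqref{e-wt} shows that, for large $n$, the neutral element of $N_n$ is conjugate to $h$. Thus $N_n^k\neq0$ on $V_h$. Moreover $\on{Ad}(z_n\lambda(\Fr))N_n=q^{-1}N_n$. Decomposing $N_n$ under the commuting semisimple elements $z_n$ and $\lambda(\Fr)$, we see that for large $n$ the element $z_n$ fixes $N_n$, and $(\lambda,N_n)$ is a Weil--Deligne parameter. By Lemma~\ref{l-open}, it is conjugate to $\varphi$. The order of $z_n$ thus divides $|S_\varphi|$, and so $z_n=1$ for large $n$.

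The $\Pi_{n,v}$ now have the same cuspidal support as $\pi$, so they form a finite set. Points of the unitary dual are closed, so $\Pi_{n,v}\simeq\pi$ for large $n$. By Lemma~\ref{l-open}, $\sigma_n|_W$ is conjugate to $\varphi$. The same argument at $w$ shows that $\sigma_n$ restricts there to the Steinberg parameter. Hence $\sigma_n$ is large.
\end{proof}

\section{Shtukas and proof of Proposition~\ref{p-global}}\label{s-sht}

A large parameter $\sigma$ has finite centralizer, so $\nu=0$ in \eqref{e-wt}. Its monodromy at $v$ therefore has neutral element $h$, and $\sigma|_W$ is conjugate to $\varphi$ by Lemma~\ref{l-open}. It remains to construct $\Phi$.

\subsection{The global cohomology}
Let $U\subset G(K)$ be a principal congruence subgroup. For a finite set $J$ and $V\in\Rep(\Gad^J)$, let $\Sht_{J,V}$ be the stack of global shtukas of level $N^v$ and $U$. Let $H^n_{J,V}$ be the cohomology with compact support of its Satake sheaf at a geometric generic point of $Y^J$. We omit $J$ when it has one element.

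We use the following results of Xue \cite{Xue1,Xue2,Xue3}, which extend those of \cite{Laf}.
\begin{itemize}
\item The cohomology sheaves are ind-lisse away from the level. The $J$-th power of the Weil group of $F$ acts on $H^n_{J,V}$, compatibly with fusion and with the Hecke operators.
\item With rational or integral coefficients, $H^n_{J,V}$ is finitely generated over the spherical Hecke algebra at one unramified place.
\item The excursion operators act on $H^n_{J,V}$, include the spherical Hecke operators, and are compatible with constant terms. Their systems of eigenvalues correspond to semisimple global parameters.
\end{itemize}
For the trivial representation, $H^0_{\mathbf 1}$ is the space of compactly supported automorphic functions, and $H^n_{\mathbf 1}=0$ for $n\neq0$. Let $\mf m\subset\mathbb T$ be the maximal ideal attached to the contragredient of $\Pi$.

Following Drinfeld (see \cite{LZ}), we put $\mc N^n=\bigoplus_VH^n_V\otimes V^*$, the sum running over the irreducible representations of $\Gad$. Then $H^n_V=(\mc N^n\otimes V)^{\wh G}$. For elements $\gamma_1,\dots,\gamma_r$ of the global Weil group, their action on the first factor of $H^n_{V'\otimes V}$ makes $\mc N^n$ an equivariant module over $\mc O(\Gad^r)$. The invariant functions act by excursion operators. We always take $\gamma_1=\gamma$, so that $\Kos$ is defined on $\Gad^r$.

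\begin{lem}\label{l-LZ}
\begin{itemize}
\item[(i)] The dual of $(H^0_{\mathbf 1})_{\mf m}$ is $\mc A^U$. We have $(H^n_V)_{\mf m}=0$ for $n\neq0$, and $(H^0_V)_{\mf m}\simeq(H^0_{\mathbf 1})_{\mf m}^{\oplus\dim V}$ as modules over the Hecke algebras at all places.
\item[(ii)] The complex $\Kos\otimes\mc N^0_{\mf m}$ is acyclic.
\end{itemize}
\end{lem}

\begin{proof}
By finite generation, only finitely many parameters $\sigma'$ occur in a given $H^n_V$ above $\mf m$. By Chebotarev's theorem, $V'\circ\sigma'\simeq V'\circ\sigma$ for every self-dual $V'$. Taking $V'=V_h$, we see that $f(\sigma'|_W)\neq0$.

Taking $V'=\wh{\mf g}$, we see that $\sigma'$ has trivial centralizer in $\Gad$. Indeed, if $\sigma$ has dense image, so does $\sigma'$. Otherwise the centralizer of $\sigma'$ is finite and fixes a regular nilpotent element, whose centralizer in $\Gad$ is unipotent.

Choose $\gamma_1,\dots,\gamma_r$ whose images generate a Zariski dense subgroup of the image of $\sigma'$. The corresponding point of $\Gad^r$ has closed orbit and trivial stabilizer. By Luna's slice theorem, $\Gad^r\to\Gad^r/\!/\Gad$ is a torsor near its image. After localization at $\sigma'$, the module $\mc N^n$ therefore descends to its invariants $H^n_{\mathbf 1}$, and $V$ descends to a free module of rank $\dim V$. So $(H^n_V)_{\sigma'}\simeq(H^n_{\mathbf 1})_{\sigma'}^{\oplus\dim V}$, compatibly with all Hecke operators.

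For each proper Levi subgroup, some invariant function vanishes on its $r$-tuples but not at $\sigma'$. By compatibility with constant terms, $(H^0_{\mathbf 1})_{\sigma'}$ consists of cusp forms, and so is finite dimensional. Summing over $\sigma'$ gives (i).

The closed invariant set $\{f=0\}$ does not meet the closed orbit of $\sigma'$. So the ideal of the entries of $f$ contains an invariant function that is nonzero at $\sigma'$. This ideal kills the Koszul cohomology, and (ii) follows.
\end{proof}

\subsection{Shtukas with legs near $v$}
The next construction is the function field version of the Igusa stack, which is due to Li-Huerta \cite{LH2}. We recall the case we need.

Let $C$ be a completed algebraic closure of $K$, let $t$ be a uniformizer of $K$, and let $\varpi$ be its image in $C$. For $S$ affinoid perfectoid over $C$, the adic curve $Y_S$ contains the open neighbourhood $D_S=S\times\on{Spa}\mc O_K$ of $v$. The quotient of $D_S^*=\{t\neq0\}$ by the Frobenius of $S$ is the Fargues--Fontaine curve.

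Let $\Igs(S)$ be the groupoid of Frobenius equivariant $G$-torsors on $(Y\smallsetminus v)_S$, with an equivariant trivialization along $N^v$. This is a v-stack, by descent for torsors \cite[\S19.5]{SW}. Restriction to $D_S^*$ defines a morphism $\loc:\Igs\to\Bun_G$. Let $\mathbb B\subset\on{Spd}K\times_{\mathbb F_q}\on{Spd}C$ be the circle $|t|=|\varpi|$.

\begin{lem}\label{l-igusa}
Over $\mathbb B^J$, the analytification of $\Sht_{J,V}$ is isomorphic to
$$\Igs\times_{\Bun_G}\Hck_{J,V}\times_{\Bun_G}[*/U].$$
The isomorphism is compatible with Satake sheaves, with fusion, and with the Hecke correspondences at all places.
\end{lem}

\begin{proof}
By GAGA (see \cite{LH1}), a point of the left side is a $G$-torsor $\mc E$ on $Y_S$ with level structures and with a Frobenius structure that is meromorphic along the legs. The legs lie on a circle which meets each Frobenius orbit at most once.

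On each side of this circle $\mc E$ is Frobenius equivariant. So it defines two bundles $\mc E_{\rm in}$ and $\mc E_{\rm out}$ on the Fargues--Fontaine curve. The Frobenius structure along the circle is a modification between them, with the same completions along the legs. This identifies the Satake sheaves.

Germs along $t=0$ of Frobenius equivariant $G$-torsors are equivalent to pro-\'etale $G(\mc O_K)$-torsors on $S$ (see \cite[\S22.6]{SW} and \cite{LH1}). So the extension of $\mc E_{\rm in}$ across $t=0$, with its level structure, is the same as a lift of $\mc E_{\rm in}$ to $[*/U]$. Finally, replacing $\mc E|_{D_S^*}$ by the inverse image of $\mc E_{\rm out}$ gives a point of $\Igs$. These operations are inverted by gluing, and they commute with changes of level and with collisions of legs.
\end{proof}

\subsection{End of the proof}
Let $\mc O_E$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing $\sqrt q$ and the Hecke eigenvalues of $\Pi$. The functor $B\mapsto\RHom(\loc^*B,\mc O_E)$, computed in solid sheaves on $\Igs$, takes colimits to limits. It is therefore represented by an object $\mc F$ of $D_{\rm lis}(\Bun_G,\mc O_E)$. The algebra $\mc H^v$ acts on $\mc F$ by finite \'etale correspondences. For compact $B\in\mc D$ we define $\Phi^n(B)$ as the localization of $\Hom(B,\mc F\otimes\Lambda[n])$ at the maximal ideal of $\mathbb T$ attached to $\Pi$. Put $B_U=[\text{c-}\Ind_U^{G(K)}\Lambda]$.

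\begin{lem}\label{l-Phi}
We have $\Phi^n(T_VB_U)=0$ for $n\neq0$, and $\Phi^0(T_VB_U)$ is the dual of $(H^0_V)_{\mf m}$. This duality is functorial in $V$ and compatible with Hecke operators. For $V=V'\otimes V''$, it is compatible with the action of $I$ on the first factor.
\end{lem}

\begin{proof}
We first use coefficients $\mc O_E/\ell^r$. Consider the relative homology of $\Igs\times\mathbb B^J\to\mathbb B^J$ with values in $\loc^*T_VB_U$. By base change, Lemma~\ref{l-igusa} and \cite[Proposition VII.5.2]{FS}, it is the direct image with compact support of the Satake sheaf on the analytification of $\Sht_{J,V}$. By \cite[\S27]{Sch17}, this is the inverse image of the algebraic direct image.

Take $J=\{1,2\}$ and fix the second leg at $\varpi$. The separable closure of $K$ defines an $I$-torsor over $\mathbb B$. It is connected, because each of its finite layers is again a circle. On both sides the cohomology sheaves are associated with representations of $I$ through this torsor: on one side by (B), and on the other by Xue's theorem. So the isomorphism of stalks at $\varpi$ is $I$-equivariant.

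Dualizing and letting $r\to\infty$, we identify $\RHom(T_VB_U,\mc F)$, formed with integral coefficients, with the derived $\mc O_E$-dual of the integral cohomology of $\Sht_V$. That cohomology is finitely generated over a noetherian Hecke algebra, and $\bigoplus_n(H^n_V)_{\mf m}$ is finite dimensional. So some integral Hecke operator outside $\mf m$ maps it into a finitely generated $\mc O_E$-module. Consequently localization commutes with passing to the dual, and Lemma~\ref{l-LZ}(i) concludes.
\end{proof}

Let $\pi$ have finite length. For small $U$ it has a finite resolution by summands of finite sums of copies of $\text{c-}\Ind_U^{G(K)}\Lambda$. Lemmas~\ref{l-Phi} and \ref{l-LZ}(i) then give Proposition~\ref{p-global}(i).

The terms of $\Kos*T_VB_U$ are of the form $T_{V''}B_U$. Its differentials are composites of morphisms of representations of $\wh G$ with the operator $(\gamma-1)^k$ on one tensor factor $V_h$. By Lemma~\ref{l-Phi}, the value of $\Phi$ on this object is computed by the dual of the complex $(\Kos\otimes\mc N^0_{\mf m}\otimes V)^{\wh G}$. This is acyclic by Lemma~\ref{l-LZ}(ii). Using the resolutions again, we see that $\Phi$ vanishes on $\mc C_0$. Proposition~\ref{p-global}(ii) now follows from Lemma~\ref{l-quot}(ii). \qed

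\section{Characters and proof of Proposition~\ref{p-char}}\label{s-char}

Over a $p$-adic field, Proposition~\ref{p-char} is proved in \cite[\S6]{HKW}. We follow that proof. The difficult computation of local terms in \cite[\S5]{HKW} is not needed here: in equal characteristic $B^+_{\rm dR}(C)=C[[\xi]]$, so the affine Grassmannian is the analytification of the usual one.

We use the formalism of \cite[\S\S4.3--4.6]{HKW}, which concerns v-stacks and does not involve the local field. We work over $\on{Spd}C$, with coefficients $\mc O_E/\ell^r$. A universally locally acyclic (ULA) sheaf $\mc G$ has a characteristic class $\on{cc}(\mc G)$, which is a section of the dualizing complex of the inertia stack. It has the following properties.
\begin{itemize}
\item[(1)] It commutes with open restrictions and proper direct images.
\item[(2)] On $[*/G(K)]$, the class of an admissible complex is its trace distribution.
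\item[(3)] Let a smooth algebraic group $H$ over $C$ act on a smooth projective variety $D$, and let $G(K)\to H(C)$ be continuous. By the K\"unneth formula, the class of the inverse image of an admissible $\pi$ on $[D/G(K)]$ is the product of $\on{cc}(\pi)$ with the class of the constant sheaf on $[D/H]$. The second factor is given by the Lefschetz local terms, which equal $1$ at transversal fixed points.
\end{itemize}

The parameter $\lambda$ is $\ell$-adically bounded, so the cuspidal support of $\pi$ has integral central character. Hence $\pi$ has an integral structure \cite[II.4]{Vig}, and we may argue modulo $\ell^r$ for every $r$.

Let $D$ be a Bott--Samelson variety over the neutral component of the affine Grassmannian, induced from the Iwahori subgroup so that $G(C[[\xi]])$ acts on it. By the decomposition theorem and parity, the direct image of its constant sheaf is rationally a sum of even shifts of Satake sheaves. Let $V$ be the sum of the corresponding representations. By triangularity, the classes of these $V$ span the rational representation ring of $\Gad$. So it suffices to treat them. By the Bia{\l}ynicki-Birula decomposition, $\dim V(\mu)$ is the number of torus fixed points of $D$ above $\xi^\mu$.

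The variety $D$ defines a correspondence $\Bun_G\xleftarrow{p_1}Z\xrightarrow{p_2}\Bun_G$, and both maps are fibrations in Bott--Samelson varieties. We must compute the character of $i_1^*p_{2*}p_1^*[\pi]$. The sheaf $p_1^*[\pi]$ is ULA, since $[\pi]$ is and $p_1$ is smooth. By (1) and (2), this character is the direct image of $\on{cc}(p_1^*[\pi])$.

Let $g$ be elliptic, with centralizer $T$. The torus $T$ splits over $C[[\xi]]$, and $a(g)-1$ is a unit there for every root $a$. So the fixed points of $g$ in the fibre of $p_1$ or $p_2$ are those of $T$, and they are transversal. A fixed point above $\xi^\mu$ is a modification of the trivial $T$-bundle of type $\mu$. Since $T$ is anisotropic and $\mu$ lies in the coroot lattice, the resulting $G$-bundle is again trivial. The automorphism induced on it by $g$ is the stable conjugate $g_{\pm\mu}$.

Over the elliptic set, the inertia stack of $p_2^{-1}([*/G(K)])$ therefore lies in the open substack $p_1^{-1}([*/G(K)])=[D/G(K)]$. By (3), $\on{cc}(p_1^*[\pi])$ is there the inverse image of $\on{cc}(\pi)$. Both projections from this part of the inertia stack to the stack of elliptic conjugacy classes are finite \'etale. Locally they are given by stable conjugacies of maximal tori, which preserve the Weyl discriminant. By the Weyl integration formula, the character at $g$ is thus the sum of the values $\Theta_\pi(g_{\varepsilon\mu})$ over the fixed points. This is the formula of Proposition~\ref{p-char}. \qed

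\begin{rem}
Sections~\ref{s-eq} and \ref{s-eis} do not use the characteristic of $K$. So Proposition~\ref{p-local} also holds over $p$-adic fields, for the parameters of \cite{FS}. The function field is used to show that $\Sigma_\varphi$ is all of $\Temp_\varphi$ and that no shifts occur in \eqref{e-n}. We have no proof of these two facts over $p$-adic fields.
\end{rem}

\end{document}
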